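# Tight Bounds on All-Subsets Important Separators with Applications to Vertex Sparsifiers in Directed Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $S$ and $T$ be vertex sets in a directed graph, and write $\binom{x}{\le k}=\sum_{i=1}^k\binom xi$. Anand, Lee, Li and Saranurak (ICALP 2025) proved that the important $A$-$B$ separators of size at most $k$, taken over all $A\subseteq S$ and $B\subseteq T$, number at most $4^k\binom{|S|}{\le k}\binom{|T|}{\le 2k}$. We improve this to
$$\binom{|S|}{\le k}\binom{2|T|-1}{\le k},$$
with a matching enumeration algorithm. The bound is optimal up to a factor $2^{O(k)}$ for every $|S|$ and every $k<|T|$. For fixed $k$ we also find the leading constant: the maximum is $(1+o(1))\frac{(|S||T|)^k}{k^k\,k!}$ as $|S|,|T|\to\infty$. Moreover, all these separators together use at most $2^{k-1}|S||T|$ vertices outside $T$, which is tight up to a factor $1-k/|T|$. We obtain the following applications.

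1. Under $k$ vertex failures, a source can reach at most $1+\binom{2|T|-1}{\le k}$ different subsets of $T$.
2. Every digraph with $t$ terminals has a sparsifier on $2^{c-1}t^2+t$ vertices that preserves all important separators of size at most $c$ between terminal sets. The previous bound was $\binom{t}{\le 3c}2^{O(c)}$.
3. Every digraph with $t$ terminals has a sparsifier on $t^2+t$ vertices that preserves all minimum vertex cuts between terminal sets. This improves the $O(t^3)$ bound of Kratsch and Wahlström and is optimal up to a constant factor.

## 1 Introduction

Many parameterized algorithms for cut problems rest on the fact that there are few important separators between two given vertex sets (see [CFK+15, Chapter 8]). Sparsification and fault tolerance require the same control for all pairs of terminal subsets at once. Anand, Lee, Li and Saranurak [ALLS25] proved such a bound and used it to construct sample sets, balanced separators and vertex sparsifiers in directed graphs.

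This paper determines the right order of that bound. It also determines how many vertices the separators can occupy, which leads to optimal sparsifiers. Throughout, $G$ is a digraph with vertex set $V$, $n$ vertices and $m$ arcs. The sets $S,T\subseteq V$ are nonempty, and $\sigma=|S|$, $\tau=|T|$.

| Quantity | Known | This work |
|---|---|---|
| Number of separators | $4^k\binom{\sigma}{\le k}\binom{\tau}{\le 2k}$ [ALLS25] | $\binom{\sigma}{\le k}\binom{2\tau-1}{\le k}$ |
| Sparsifier for important separators of size $\le c$ | $\binom{\tau}{\le 3c}2^{O(c)}$ [ALLS25] | $2^{c-1}\tau^2+\tau$ |
| Sparsifier for all minimum cuts | $O(\tau^3)$ [KW20, KK26] | $\tau^2+\tau$ |

### 1.1 All-Subsets Important Separators

A set $X\subseteq V$ is an *$A$-$B$ separator* if it meets every directed path from $A$ to $B$. It may contain vertices of $A$ and $B$. Let $R_A(X)$ be the set of vertices reachable from $A$ in $G\setminus X$. The separator $X$ is *important* if it is inclusion-wise minimal and no $A$-$B$ separator $Y$ satisfies both $|Y|\le |X|$ and $R_A(Y)\supsetneq R_A(X)$. We count only nonempty separators.

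The notion is due to Marx [Mar06]. For a fixed pair $A,B$, the bound $4^k$ on the number of important separators of size at most $k$ comes from Chen, Liu and Lu [CLL09]. Over all $A\subseteq S$ and $B\subseteq T$, the upper bound of [ALLS25] is $4^k\binom{\sigma}{\le k}\binom{\tau}{\le 2k}$. Their lower bounds are $\binom{\sigma}{\le k}$ and $\binom{\tau}{\le k}$, in separate graphs. For fixed $k$ and $\sigma=\tau$, this leaves the answer between $\tau^k$ and $\tau^{3k}$. We show that it has order $\tau^{2k}$.

**Theorem 1.1 (All-Subsets Important Separators).** *For any $S,T\subseteq V$, not necessarily disjoint, there are at most*
$$\beta=\binom{\sigma}{\le k}\binom{2\tau-1}{\le k}$$
*important $A$-$B$ separators of size at most $k$ over all $A\subseteq S$ and $B\subseteq T$. They can be listed in time $O(\beta k(m+n))$.*

Projecting subsets of $T\times\{0,1\}$ to $T$ gives $\beta\le 3^k\binom{\sigma}{\le k}\binom{\tau}{\le k}$. So the new bound improves the old one for all parameters.

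Let $N_k(\sigma,\tau)$ be the largest possible number of these separators for disjoint $S$ and $T$. The only important separator that can have $\tau$ or more vertices is $T$ itself, so the range of interest is $k<\tau$.

**Theorem 1.2 (Tightness).**

1. *For all $\sigma\ge1$ and $1\le k<\tau$, we have $N_k(\sigma,\tau)=2^{\pm O(k)}\binom{\sigma}{\le k}\binom{\tau}{\le k}$.*
2. *For fixed $k$ and $\tau\to\infty$, we have $N_k(1,\tau)=(1+o(1))\,(2\tau)^k/k!$.*
3. *For fixed $k$ and $\sigma,\tau\to\infty$, we have $N_k(\sigma,\tau)=(1+o(1))\,(\sigma\tau)^k/(k^k\,k!)$.*

Thus Theorem 1.1 is asymptotically exact for one source. When $k$ grows with $\sigma$ and $\tau$, we do not determine the base of the exponential factor in part 1. The constructions behind Theorem 1.2 are in the appendix.

The sample sets of [ALLS25] come from a bound of $4^k\binom{\tau}{\le 2k}$ on the number of reachability profiles of a source. That bound improves as well.

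**Corollary 1.3.** *For fixed $A\subseteq V$, there are at most $1+\binom{2\tau-1}{\le k}$ different sets $R_A(F)\cap T$ with $|F|\le k$.*

### 1.2 The Union of Important Separators

For a fixed pair $A,B$, Razgon bounded the number [Raz10] and the union [Raz11] of important separators in terms of their excess over the minimum cut. For all subsets, [ALLS25] bounds the union by adding up the sizes of the separators, which puts $k$ in the exponents of $\sigma$ and $\tau$. In fact the union is linear in each of them.

**Theorem 1.4.** *At most $2^{k-1}\sigma\tau$ vertices outside $T$ lie in an important $A$-$B$ separator of size at most $k$ for some $A\subseteq S$ and $B\subseteq T$. For all $\sigma\geq 1$ and $1\le k<\tau$, some digraph has at least $2^{k-1}\sigma(\tau-k)$ such vertices.*

### 1.3 Vertex Cut Sparsifiers

A vertex cut sparsifier for a terminal set $T$ is a small digraph containing $T$ with the same minimum cut values between sets of terminals. The sparsifier of [ALLS25] also preserves the important separators of size at most $c$. It has $\binom{\tau}{\le 3c}2^{O(c)}$ vertices and takes time $\binom{\tau}{\le 3c}2^{O(c)}(m+n)$ to build.

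**Theorem 1.5.** *Given $G$, $T$ and $c\geq 1$, one can deterministically compute, in time $O\big(c\tau\binom{2\tau-1}{\le c}(m+n)\big)$, a digraph $G'$ with $T\subseteq V(G')\subseteq V$ and $|V(G')|\le 2^{c-1}\tau^2+\tau$ such that, for all $A,B\subseteq T$, the important $A$-$B$ separators of size at most $c$ are the same in $G$ and $G'$.*

By the lower bound in Theorem 1.4, with half of the terminals as sources, this size is optimal up to a factor $4+o(1)$ when $c=o(\tau)$.

For minimum cuts of any size, the standard tool is the cut-covering lemma of Kratsch and Wahlström [KW20]. It finds $O(\sigma\tau r)$ vertices containing a minimum $A$-$B$ separator for all $A\subseteq S$ and $B\subseteq T$, where $r$ is the minimum $S$-$T$ cut value. Koana and Kumabe [KK26] derandomized it. He, Li and Wahlström [HLW21] obtained sparsifiers with $O(\tau^2)$ vertices for acyclic digraphs and proved that $\Omega(\tau^2)$ are necessary. To our knowledge, $O(\tau^3)$ has remained the best bound for general digraphs (see [ESW26, Table 1]). The simplest case of our method removes the extra factor.

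**Theorem 1.6 (Cut Covering).** *There is a set of at most $\sigma\tau+\tau$ vertices that contains a minimum $A$-$B$ separator for all $A\subseteq S$ and $B\subseteq T$. It can be found in randomized polynomial time with error probability $2^{-\Omega(n)}$. Consequently, every digraph has a sparsifier on at most $\tau^2+\tau$ vertices that preserves the minimum $A$-$B$ cut value for all $A,B\subseteq T$.*

### 1.4 Techniques and Overview

**Counting separators.** The proof in [ALLS25] shows that $k$ sources and $2k$ sinks suffice to witness importance. It also shows that $2k$ sinks can be necessary, so the exponent cannot be lowered by finding smaller witnesses. We keep their reduction to $k$ sources, but we never guess $B$. Instead we run a branching process in the style of [CLL09] against all of $T$, treating each reachable terminal as a cut vertex of cost one. The cut value then never exceeds $\tau$. Each branching step selects a separator vertex, reaches a terminal, or raises the cut value. So a separator of size $k$ is encoded by a word of length $2\tau-1$ with $k$ ones.

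**The leading constant.** When $\sigma$ is large, the main term comes from separators with one vertex for each of $k$ sources. Each source then contributes only its dominator tree. A shifting argument replaces the trees by linear orders, for which the count is easy.

**The union.** Following [KW20], we give each relevant vertex a product of a source-side function and a sink-side function, and we show that the products are linearly independent. In [KW20] a third factor makes the resulting matrix diagonal. In [HLW21] a topological order makes it triangular. We make it diagonally dominant by using very small arc weights, which works in the presence of cycles. This already gives Theorem 1.6.

An important separator need not be linked to the sources by disjoint paths, so Theorem 1.4 needs a richer source side. We build a space of dimension $2^{k-1}$ that *approximately* contains the required functions for all separators at once. Its dimension doubles each time the cut size grows by one, as the bound does in the fault-tolerant subgraphs of [BCR18].

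## 2 All-Subsets Important Separators

This section proves Theorem 1.1 and Corollary 1.3. Let $N^+(R)$ be the set of out-neighbours of $R$, and put
$$\partial_AR=(A\cup N^+(R))\setminus R .$$
We omit $A$ when it is clear. The set $\partial_A R_A(X)$ consists of those $x\in X$ that are reachable from $A$ in $G\setminus(X\setminus\{x\})$.

**Definition 2.1.** $X$ is *closest to $B$* if every $X$-$B$ separator other than $X$ is larger than $X$.

The next three lemmas are standard or appear in similar form in [ALLS25].

**Lemma 2.2.** *For an $A$-$B$ separator $X$ with $R=R_A(X)$, the following are equivalent.*

- *(i) $X$ is important.*
- *(ii) Every $A$-$B$ separator $Y\ne X$ disjoint from $R$ is larger than $X$.*
- *(iii) $X=\partial R$, and $X$ is closest to $B$.*

*Proof.* Since $\partial R\subseteq X$ is a separator, each condition implies $X=\partial R$.

If $Y$ violates (ii), pick $x\in X\setminus Y$. Then $R_A(Y)\supseteq R\cup\{x\}$, so (i) fails. Conversely, proper subsets of $X$ and separators with a larger reachable set are disjoint from $R$. So (ii) implies (i).

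Assume (ii), and let $Y\ne X$ be an $X$-$B$ separator. Every $A$-$B$ path avoids $R$ from its last vertex in $X$ onwards. Hence $Y\setminus R$ is an $A$-$B$ separator. It either equals $X$ or is larger than $X$, and in both cases $|Y|>|X|$.

Finally, every $X$-$B$ path extends backwards through $R$ to $A$. So an $A$-$B$ separator disjoint from $R$ is an $X$-$B$ separator, and (iii) implies (ii). ∎

**Lemma 2.3.** *Let $X$ be an important $A$-$B$ separator with $B\subseteq T$. For $a\in A$ put $X_a=\partial_{\{a\}}R_{\{a\}}(X)$.*

- *(a) $|X|\le|B|$, and $X$ is an important $A$-$(T\setminus R_A(X))$ separator.*
- *(b) $X=\bigcup_{a\in A}X_a$. For every $A'\subseteq A$, the set $\bigcup_{a\in A'}X_a$ is an important $A'$-$B$ separator.*

*Proof.* We use condition (iii). For (a), note that $B$ is an $X$-$B$ separator, and that a set closest to $B$ is closest to every superset of $B$.

For (b), the set $X'=\bigcup_{a\in A'}X_a$ equals $\partial_{A'}R_{A'}(X)$, and $R_{A'}(X')=R_{A'}(X)$. If $Y$ is an $X'$-$B$ separator with $|Y|\le|X'|$, then $Y\cup(X\setminus X')$ is an $X$-$B$ separator of size at most $|X|$. It therefore equals $X$, which forces $Y=X'$. ∎

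**Lemma 2.4.** *For every $A$-$B$ separator $F$ there is an important one $X$, possibly empty, with $|X|\le|F|$ and $R_A(X)\supseteq R_A(F)$.*

*Proof.* Among the smallest separators disjoint from $R_A(F)$, take one whose reachable set is maximal. ∎

We now bound the number of separators for one source set.

**Lemma 2.5.** *Fix $A\subseteq V$ and $i\ge1$. At most $\binom{2\tau-1}{i}$ sets of size $i$ are important $A$-$B$ separators for some $B\subseteq T$.*

*Proof.* For $Q\subseteq V$ define
$$g(Q)=|\partial Q|+|Q\cap T|.$$
This function is submodular, because $|\partial Q|=|A\cup Q\cup N^+(Q)|-|Q|$. A *state* is a pair $(R_0,D)$ with $D\subseteq\partial R_0$. Its *potential* is
$$\Phi(R_0,D)=\min\{g(Q): R_0\subseteq Q\subseteq V\setminus D\}.$$

Let $X$ be an important $A$-$B$ separator of size $i$, and let $R=R_A(X)$. Start from the state $(\emptyset,\emptyset)$. While $D\ne\partial R_0$, choose $y\in\partial R_0\setminus D$ by a fixed rule, such as first-in first-out. If $y\in X$, *select* $y$ by adding it to $D$. Otherwise *pass* $y$ by adding it to $R_0$.

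Since $X=\partial R$, we always have $R_0\subseteq R$ and $D\subseteq X$. At the end $\partial R_0\subseteq X$, which gives $R_0=R$ and $D=X$.

Call a step *free* if $y\notin T$ and $\Phi(R_0\cup\{y\},D)=\Phi(R_0,D)$. This condition does not refer to $X$.

*Every free step is a pass.* Let $Q$ attain $\Phi(R_0\cup\{y\},D)$. The set $Q\cap R$ is feasible for $(R_0,D)$, so $g(Q\cap R)\ge g(Q)$. Submodularity gives $g(Q\cup R)\le g(R)$. Consider
$$Y=\partial(Q\cup R)\ \cup\ \big(T\cap(Q\setminus R)\big).$$
An $A$-$B$ path either has a first vertex outside $Q\cup R$ or ends in $T\cap(Q\setminus R)$. So $Y$ is an $A$-$B$ separator. It is disjoint from $R$, and $|Y|=g(Q\cup R)-|R\cap T|\le|X|$. Lemma 2.2(ii) gives $Y=X$. As $y\in Q\setminus T$, we have $y\notin Y=X$.

*At most $2\tau-1$ steps are not free.* By Lemma 2.3(a),
$$g(R)=|X|+|R\cap T|\le\tau .$$
The potential never decreases, and it is at most $g(R)$ because $R$ is always feasible. Initially it is at least $1$. Indeed, $G$ has an $A$-$T$ path since $X\neq\emptyset$, and this path meets $\partial Q\cup(Q\cap T)$ for every $Q$.

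A non-free pass of a non-terminal raises the potential, so there are at most $\tau-1$ of these. The other non-free steps are selections and passes of terminals. There are exactly $|X|+|R\cap T|\le\tau$ of them.

Write $1$ for each selection and $0$ for each non-free pass, and pad with zeros to length $2\tau-1$. The word has exactly $i$ ones. From it we can replay the process, recognizing both the free steps and the end. So the word determines $X$. ∎

*Proof of Theorem 1.1.* By Lemma 2.3(b), each separator $X$ is important for some $A\subseteq S$ with $1\le|A|\le|X|$. Lemma 2.5 now gives the bound $\beta$.

To list the separators, fix such an $A$ and explore both outcomes of every non-free step. Abandon a branch when $\Phi>\tau$. End it, with candidate $D$, when $|D|=k$ or $D=\partial R_0$. By the proof of Lemma 2.5, every required separator is a candidate.

We maintain $\Phi$ as a maximum flow value. Split each vertex $u$ into an arc $u^{\rm in}u^{\rm out}$ of capacity $1$. Add an arc of capacity $1$ from $u^{\rm out}$ to the sink for each $u\in T$. Add arcs of infinite capacity

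- from $u^{\rm out}$ to $w^{\rm in}$ for each arc $uw$ of $G$;
- from the source to $a^{\rm in}$ for $a\in A$, and to $u^{\rm out}$ for $u\in R_0$;
- from $u^{\rm out}$ to the sink for $u\in D$.

For feasible $Q$, the cheapest cut whose source side has out-nodes exactly $Q$ costs $g(Q)$. So the maximum flow value is $\Phi$. A step only adds an arc, so we keep the old flow and augment one unit at a time.

A step is free exactly when $y\notin T$ and $y^{\rm out}$ cannot reach the sink in the residual network. Such a step does not change which nodes can reach the sink. A whole run of free steps therefore takes time $O(m+n)$.

Label the edges of the search tree by $1$ for selections and $0$ for non-free passes. Insert one more edge labelled $0$ for each augmentation, except the first augmentation after a non-free pass of a non-terminal. The depth of a node is then at most the flow value plus $|R_0\cap T|+|D|$. Since $|R_0\cap T|+|D|\le\Phi$ in every state, the depth is at most $2\tau+2$.

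Different nodes spell different words, and only nodes with fewer than $k$ ones are expanded. There are at most $\binom{2\tau+3}{\le k}=O\big(\binom{2\tau-1}{\le k}\big)$ such nodes, and each costs $O(m+n)$.

Finally, test each candidate $D$ against Lemma 2.2(iii) with $B=T\setminus R_A(D)$. This takes $O(k)$ graph searches. Repetitions are removed with a trie in time $O(kn)$ per candidate. ∎

*Proof of Corollary 1.3.* Apply Lemma 2.4 with $B=T\setminus R_A(F)$. The resulting $X$ has $R_A(X)\cap T=R_A(F)\cap T$. Either $X$ is empty or it is counted by Lemma 2.5. ∎

## 3 The Leading Constant for Many Sources

Here we prove the upper bound in part 3 of Theorem 1.2. Constants in this section may depend on $k$.

**Lemma 3.1.** $N_k(\sigma,\tau)\le(\sigma/k)^k\binom{\tau}{k}+O(\sigma^{k-1}\tau^k+\sigma^k\tau^{k-1}\log\tau)$ *for* $\tau\ge2$.

*Proof.* For each separator $X$, choose $A$ and $B$ for which it is important, with $A$ inclusion-wise minimal. By Lemma 2.5, only $O(\sigma^{k-1}\tau^k)$ separators have $|A|<k$.

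For the others, Lemma 2.3(b) and minimality show that each $X_a$ contains a vertex lying in no other $X_{a'}$. So $|A|=|X|=k$, and each $X_a=\{x_a\}$ is an important $a$-$B$ separator. At most $\sigma(2\tau-1)$ vertices form such singletons. Hence only $O(\sigma^{k-1}\tau^k)$ of these separators contain a terminal. We discard them too.

**Trees.** Let $T_a$ be the set of terminals reachable from $a$. A vertex $x$ *dominates* $u$ if every $a$-$u$ path contains $x$. On the vertices reachable from $a$, this is the ancestor relation of a rooted tree [LT79]. So the nonempty sets $\{u\in T_a: x\text{ dominates }u\}$, together with the singletons of $T_a$, form a laminar family. View this family as a rooted tree $\mathcal F_a$ with leaf set $T_a$. A set $C$ *splits* a node of $\mathcal F_a$ if it meets at least two children of that node.

The vertex $x_a$ is the deepest common dominator of the nonempty set $B\cap T_a$. A deeper one would be an $\{x_a\}$-$B$ separator, contrary to Lemma 2.2(iii). Since $x_a\notin T$, we have $|B\cap T_a|\ge2$.

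Let $\Lambda_a$ be the set of terminals in $T_a$ dominated by $x_a$. It is the smallest node of $\mathcal F_a$ containing $B\cap T_a$, so $B$ splits it. It also determines $x_a$, which is its deepest common dominator.

Order the children of each node so that a largest child comes last. This orders $T_a$. Put $T\setminus T_a$ at the end to obtain a linear order $<_a$ on $T$. Let $h=\lfloor\log_2\tau\rfloor$, and give each source $a$ three kinds of *options*.

- A *node* $\Lambda$ of $\mathcal F_a$ allows the set $\Lambda\cup(T\setminus T_a)$. It is satisfied by any set that splits $\Lambda$.
- A *point* $u\in T$ allows the set $\{u':u'\ge_a u\}$. It is satisfied by any set containing $u$.
- Each of $h$ *blanks* allows $T$ and is satisfied by every set.

A tuple of options, one for each $a\in A$, is *valid* if the intersection of the allowed sets satisfies all the options. Satisfaction is preserved under supersets. So $(\Lambda_a)_{a\in A}$ is valid, and it determines $X$.

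**Shifting.** We inject the valid tuples with a node at coordinate $a$ into those with a point or blank there, leaving the other coordinates unchanged. Fix the other coordinates and let $C\subseteq T$ be the intersection of their allowed sets. Write $C\cap T_a=\{c_1<_ac_2<_a\cdots\}$.

We claim that at most $j-1+h$ nodes split by $C$ meet $\{c_1,\dots,c_j\}$. Each such node is the lowest common ancestor of some pair $c_{l-1},c_l$. At most $j-1$ nodes arise with $l\le j$. If $l>j$, then the node contains $c_j$ in a child that is not last. The node is at least twice as large as that child, so at most $h$ nodes are of this kind. This proves the claim.

List the nodes split by $C$ as $\Lambda^1,\Lambda^2,\dots$, sorted by their first element in $C$. Replace $\Lambda^i$ by the $i$th blank if $i\le h$, and by the point $c_{i-h}$ otherwise. By the claim, $c_{i-h}$ precedes every element of $\Lambda^i\cap C$. So the intersection of the allowed sets can only grow, and it satisfies the new option. This is the required injection.

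**Counting.** Shift all $k$ coordinates in turn. For each $A$, only $O(\tau^{k-1}\log\tau)$ tuples contain a blank or two equal points. In any other valid tuple, the points form a $k$-set $Q$, and the point at coordinate $a$ is the $<_a$-first element of $Q$.

Fix $Q$, and divide $S$ into $k$ classes according to this first element. The set $A$ must contain one source from each class, and then the tuple is determined. By the AM-GM inequality there are at most $(\sigma/k)^k$ choices of $A$. Summing over $Q$ proves the lemma. ∎

## 4 The Union of Important Separators

This section proves the upper bound in Theorem 1.4. We regard functions $V\to\mathbb R$ as vectors and write $\mathbf 1_v$ for the indicator of $v$. Loops are irrelevant and are discarded.

**Definition 4.1.** For $0<\eta\le\frac12$, an *$\eta$-weighting* is a matrix $W\in\mathbb R^{V\times V}$ with $0<W_{uw}\le\eta/n$ on the arcs $uw$ and zeros elsewhere. It is *generic* if the arc weights are algebraically independent over $\mathbb Q$. Its *path matrix* is $P=(I-W)^{-1}=\sum_{i\ge0}W^i$.

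We use the easy direction of the classical representation of gammoids [Mas72, Lin73].

**Lemma 4.2.** *If $W$ is generic and there are $r$ vertex-disjoint paths from $Y$ to $Z$, then the submatrix $P[Y,Z]$ has rank at least $r$.*

*Proof.* The minor indexed by the starts and ends of the paths is a rational function of the weights. It equals $\pm1$ when the arcs of the paths have weight $1$ and all others have weight $0$. So it is not identically zero. ∎

The two factors of our products come from the following lemmas.

**Lemma 4.3 (Sink side).** *There is a space $M\subseteq\mathbb R^V$ of dimension at most $\tau$ with the following property. For every important $A$-$B$ separator $X$ with $B\subseteq T$, and every $v\in X\setminus T$, some $h\in M$ has $h(v)=1$ and vanishes on $R_A(X)$.*

*Proof.* There are $|X|+1$ disjoint paths from $X\cup N^+(v)$ to $B$. Otherwise Menger's theorem gives a separator between these sets of size at most $|X|$, and it equals $X$ by Lemma 2.2(iii). Since $v\notin B$, every path from $v$ to $B$ would then meet $X\setminus\{v\}$. This would make $X\setminus\{v\}$ an $X$-$B$ separator, a contradiction.

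Take a generic weighting $W$. By Lemma 4.2, some $w\in N^+(v)$ has its row $P[w,B]$ outside the span of the rows of $P[X,B]$. So there is a column vector $c$ supported on $B$ such that $p=Pc$ vanishes on $X$ and $p(w)\ne0$. We fix one such $c$ for each triple $(X,B,v)$.

Let $R=R_A(X)$. On $R$ we have $p=Wp$, and $N^+(R)\subseteq R\cup X$. Hence $\max_R|p|\le\frac12\max_R|p|$, so $p$ vanishes on $R$.

For any matrix $W'$ supported on the arcs, $W'p$ therefore vanishes on $R$. Also $(W'p)(v)$ is a nonzero linear form in $W'$. Choose $W'$ so that none of these finitely many forms vanishes, and let $M=\{W'Pc: c\text{ supported on }T\}$. A multiple of $W'p$ is the required $h$. ∎

Fix a vertex $s$ and write $\partial=\partial_{\{s\}}$. Call $R\subseteq V$ *rooted* if each of its vertices is reachable from $s$ inside $R$. The empty set is rooted, and $\partial\emptyset=\{s\}$.

**Lemma 4.4 (Source side).** *For every $k\ge1$ and $\varepsilon>0$ there is a space $L\subseteq\mathbb R^V$ of dimension at most $2^{k-1}$ with the following property. For every rooted $R$ with $|\partial R|\le k$ and every $v\in\partial R$, some $f\in L$ satisfies $|f-\mathbf 1_v|\le\varepsilon$ on $V\setminus R$.*

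*Proof of the upper bound in Theorem 1.4.* By Lemma 2.3(b), it suffices to treat one source $s$. Let $U$ be the set of vertices outside $T$ that lie in an important $s$-$B$ separator of size at most $k$, for some $B\subseteq T$.

For each $v\in U$ fix such a separator $X_v$, and take $h_v\in M$ from Lemma 4.3. Let $H\ge1$ bound all the values $|h_v(u)|$. Apply Lemma 4.4 with $\varepsilon=1/(2nH)$, and let $f_v\in L$ be the function for $v$ and $R=R_{\{s\}}(X_v)$.

On $R$ the function $h_v$ vanishes, and off $R$ the function $f_v$ is within $\varepsilon$ of $\mathbf 1_v$. So $|f_vh_v-\mathbf 1_v|\le\frac1{2n}$ everywhere. The matrix $\big(f_v(u)h_v(u)\big)_{v,u\in U}$ is thus strictly diagonally dominant, and hence nonsingular. Its rows lie in a space of dimension at most $\dim L\cdot\dim M$. Therefore $|U|\le2^{k-1}\tau$. ∎

### 4.1 Proof of the Source-Side Lemma

We may assume that all out-degrees are at most two. To arrange this, replace the out-arcs of each vertex of larger out-degree by a binary out-tree with new internal vertices. A rooted set, together with the new vertices in the trees of its members, is rooted and has the same boundary. At the end we restrict functions to the original vertices.

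**Lemma 4.5.** *Let $R$ be rooted with $|\partial R|=r\ge2$. There are a rooted $R_0\subseteq R$ and a vertex $y\in R\cap\partial R_0$ such that, with $R_1=R_0\cup\{y\}$:*

- *$|\partial R_0|=r-1$ and $|\partial R_1|=r$;*
- *$G\setminus R_1$ has $r$ disjoint paths from $\partial R_1$ to $\partial R$.*

*Proof.* Take an inclusion-wise maximal rooted $R_0\subseteq R$ with $|\partial R_0|\le r-1$. Since $R_0\ne R$ and $R$ is rooted, there is some $y\in R\cap\partial R_0$. Maximality and the degree bound give $r\le|\partial R_1|\le|\partial R_0|+1\le r$.

Suppose the paths do not exist. Then some $C\subseteq V\setminus R_1$ with $|C|\le r-1$ separates $\partial R_1$ from $\partial R$ in $G\setminus R_1$. Every path from $s$ to $\partial R$ meets $C$ after its last vertex in $R_1$. So $R'=R_{\{s\}}(C)$ is rooted, $R_1\subseteq R'\subseteq R$, and $\partial R'\subseteq C$. This contradicts maximality. ∎

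Fix an $\eta$-weighting $W$ and a set $R$. Call the vertices outside $R\cup\partial R$ *interior*. Their in-neighbours all lie outside $R$. For a function $f$ on $V\setminus R$, let $\|f\|$ be its maximum absolute value, and define its *excess* at an interior vertex $u$ by
$$\Delta f(u)=f(u)-\sum_pf(p)W_{pu}.$$
Then
$$|f(u)|\le\eta\|f\|+|\Delta f(u)|\qquad\text{for every interior }u. \tag{1}$$
By (1), $f$ is determined by its values on $\partial R$ and its excesses. By a dimension count, these can be prescribed arbitrarily.

Let $\mathcal H(R)$ be the space of functions on $V\setminus R$ with all excesses zero. It has dimension $|\partial R|$. For $v\in\partial R$, let $f\in\mathcal H(R)$ be the function that agrees with $\mathbf 1_v$ on $\partial R$. By (1),
$$\|f\|=1\quad\text{and}\quad\|f-\mathbf 1_v\|\le\eta. \tag{2}$$

A space $L\subseteq\mathbb R^V$ *$\varepsilon$-captures* $R$ if every $f\in\mathcal H(R)$ is within $\varepsilon\|f\|$ of some member of $L$ on $V\setminus R$. By (2), Lemma 4.4 follows from the next lemma, applied with both $\eta$ and the accuracy at most $\varepsilon/2$.

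**Lemma 4.6.** *For every $r\ge1$, every generic weighting $W$ and every $\varepsilon>0$, some space of dimension at most $2^{r-1}$ $\varepsilon$-captures all rooted sets $R$ with $|\partial R|\le r$.*

*Proof.* We use induction on $r$. For $r=1$, take the span of row $s$ of $P$. This row has excess zero away from $s$ and is positive on $\partial R$. So its restriction spans $\mathcal H(R)$.

Let $r\ge2$. For each vertex $p$ that has out-neighbours, fix one of them, $\nu(p)$. Let $N$ be the $0/1$ matrix with ones at the positions $(p,\nu(p))$.

**Step 1: one extra function suffices.** Let $R$ be rooted with $|\partial R|=r$, and take $R_0,y,R_1$ from Lemma 4.5. Since the boundary grows, $y$ has two out-neighbours $w_1=\nu(y)$ and $w_2$, both interior for $R_0$. Moreover $\partial R_1=(\partial R_0\setminus\{y\})\cup\{w_1,w_2\}$.

Let $q_R$ be the function on $V\setminus R_0$ that vanishes on $\partial R_0$, has excess $1$ at $w_1$, and has excess $0$ at every other interior vertex. We claim that restriction maps $\mathcal H(R_0)+\mathbb Rq_R$ onto $\mathcal H(R)$.

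First, restriction maps this $r$-dimensional space into $\mathcal H(R_1)$. If a function in the space vanishes off $R_1$, then its zero excess at $w_2$ forces it to vanish at $y$ as well. So the map is injective, and hence onto.

Second, restriction maps $\mathcal H(R_1)$ into $\mathcal H(R)$, because $R_1\cup\partial R_1\subseteq R\cup\partial R$. The rows indexed by $\partial R_1$ of the path matrix of $G\setminus R_1$ lie in $\mathcal H(R_1)$. By Lemmas 4.2 and 4.5, their restrictions to $\partial R$ are independent. So this map is onto too, which proves the claim.

There are finitely many $R$. Hence there is $K\ge1$, depending only on $G$, $W$ and $r$, such that every $f\in\mathcal H(R)$ is the restriction of some
$$\varphi+cq_R\qquad\text{with }\varphi\in\mathcal H(R_0)\text{ and }\|\varphi\|+|c|\le K\|f\|. \tag{3}$$
Put $\delta=\min\{\frac12,\ \varepsilon/(K(4n+1))\}$.

**Step 2: producing the extra function.** Apply the induction hypothesis to a *new* generic $\delta$-weighting, with accuracy $\delta$. This gives a space $L_1$ of dimension at most $2^{r-2}$. By (2), for each $R$ as in Step 1 there is $\mu_R\in L_1$ with $|\mu_R-\mathbf 1_y|\le2\delta$ on $V\setminus R_0$.

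Return to $W$ and its path matrix $P$, and consider the row vector $\xi_R=\mu_RNP$. Since $\xi_R(I-W)=\mu_RN$, its excess at $u$ is $\sum_{p:\nu(p)=u}\mu_R(p)$. If $u$ is interior for $R_0$, all these $p$ lie outside $R_0$. So the excesses of $\xi_R$ and $q_R$ at $u$ differ by at most $2\delta n$.

Let $\varphi_R\in\mathcal H(R_0)$ agree with $\xi_R$ on $\partial R_0$. Then $\xi_R-\varphi_R-q_R$ vanishes on $\partial R_0$, and (1) gives
$$|\xi_R-\varphi_R-q_R|\le4\delta n\qquad\text{on }V\setminus R_0. \tag{4}$$

**Step 3: cancelling the remainder.** The functions $\varphi_R$ may be very large, but they are now fixed. Apply the induction hypothesis to $W$ with accuracy $\delta/(1+\max_R\|\varphi_R\|)$, obtaining a space $L_2$. Let
$$L=\{\mu NP:\mu\in L_1\}+L_2 .$$
Its dimension is at most $2^{r-1}$.

The space $L_2$ already $\delta$-captures all rooted sets with boundary of size at most $r-1$. It also approximates each $\varphi_R$ within $\delta$. By (4), $L$ approximates $q_R$ within $(4n+1)\delta$ on $V\setminus R_0$. By (3), it approximates each $f\in\mathcal H(R)$ within $K(4n+1)\delta\|f\|\le\varepsilon\|f\|$. ∎

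## 5 Vertex Cut Sparsifiers

We now derive Theorems 1.5 and 1.6. For $T\subseteq Z\subseteq V$, the *torso* $G_Z$ has vertex set $Z$. It has an arc $uw$ whenever $G$ has a $u$-$w$ path with no internal vertex in $Z$. It can be built with $|Z|$ graph searches. For $A\subseteq T$ and $X\subseteq Z$,
$$R_A^{G_Z}(X)=R_A^G(X)\cap Z. \tag{5}$$
In particular, a subset of $Z$ separates two terminal sets in $G_Z$ exactly when it does so in $G$.

*Proof of Theorem 1.5.* For each $a\in T$, list the important $a$-$B$ separators of size at most $c$ over all $B\subseteq T$, using Theorem 1.1. Let $Z$ be their union together with $T$, and output $G'=G_Z$. The running time is as claimed, and Theorem 1.4 bounds $|Z|$. By Lemma 2.3(b), $Z$ contains every important $A$-$B$ separator of size at most $c$ with $A,B\subseteq T$.

If $X$ is such a separator in $G$, then Lemma 2.2(ii) and (5) show that it is important in $G'$.

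Conversely, let $X$ be important in $G'$ with $|X|\le c$. Lemma 2.4 gives an important separator $X'$ in $G$ that is disjoint from $R^G_A(X)$ and has $|X'|\le|X|$. Then $X'\subseteq Z$, and Lemma 2.2(ii) in $G'$ gives $X'=X$. ∎

*Proof of Theorem 1.6.* By Lemma 2.4, every pair $A,B$ has a minimum separator that is important. Call $v\notin T$ *relevant* if it lies in such a separator $X$ for some $A\subseteq S$ and $B\subseteq T$. For each relevant $v$, fix $A,B,X$ and take $h_v$ from Lemma 4.3, with its matrices $W$, $P$ and $W'$. Let $H\ge1$ bound all values of all the $h_v$.

Take a generic $\eta$-weighting with $\eta=1/(4nH)$, and let $P_0$ be its path matrix. Since $X$ is a minimum separator, there are $|X|$ disjoint paths from $A$ to $X$. By Lemma 4.2, some combination $f_v$ of the rows of $P_0$ indexed by $A$ agrees with $\mathbf 1_v$ on $X$.

This function has excess zero outside $A$, and $A\subseteq R_A(X)\cup X$. The argument for (1) and (2) applies unchanged with $\partial_A$, so $|f_v-\mathbf 1_v|\le\eta$ off $R_A(X)$. Hence
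$$f_v(v)h_v(v)=1,\qquad |f_v(u)h_v(u)|\le\tfrac1{4n}\quad\text{for }u\ne v. \tag{6}$$

For $u\in V$ define
$$\psi(u)=P_0[S,u]\otimes(W'P)[u,T]\in\mathbb R^{\sigma\tau}.$$
For each relevant $v$, the value $f_v(u)h_v(u)$ is a linear functional of $\psi(u)$.

Choose $Y\subseteq V$ so that the vectors $\psi(y)$, $y\in Y$, form a basis of the span of all the $\psi(u)$, and every $\psi(u)$ has coefficients of absolute value at most $2$ in this basis. To find $Y$, start with any basis, and swap a vector in whenever it has a larger coefficient. Each swap more than doubles the volume of the basis, so the process ends. (This is the barycentric spanner procedure of [AK08].)

We have $|Y|\le\sigma\tau$. If a relevant $v$ were missing from $Y$, applying its functional to the expansion of $\psi(v)$ would give $1\le2|Y|/(4n)\le\frac12$ by (6). So $Y\cup T$ is the required set. For $S=T$, its torso is the required sparsifier.

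It remains to choose the weights efficiently. We used genericity only to make at most $4^n$ minors of each path matrix nonzero. By Jacobi's identity, each minor times $\det(I-W)$ is a polynomial of degree at most $n$ in the weights.

Draw each weight of an $\eta$-weighting uniformly from $\{j\eta2^{-4n}/n:1\le j\le2^{4n}\}$, using $\eta=\frac12$ for $W$. Draw the arc entries of $W'$ from $\{1,\dots,2^{4n}\}$. They must avoid the zeros of at most $n4^n$ linear forms. By the Schwartz–Zippel lemma, the total error probability is at most $3n4^{-n}$.

The vectors $c$ in Lemma 4.3 solve linear systems of polynomial bit length. By Cramer's rule we may therefore take $H=2^{q(n)}$ for a fixed polynomial $q$, without computing the functions $h_v$. All the $\psi(u)$ then have polynomial bit length, so there are polynomially many swaps. ∎

## A Appendix: Lower Bounds

We use the following observation twice.

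(∗) Suppose there are $|X|+1$ paths from $X$ to $B$ that are disjoint except that two of them start at $x$. Then every $X$-$B$ separator of size at most $|X|$ contains $x$.

**Lemma A.1.** *If $\sigma\ge k$ and $\tau>k$, then $N_k(\sigma,\tau)\ge\frac{k!}{k^k}\binom\sigma k\binom{\tau-1}k$.*

*Proof.* Fix $b_0\in T$. Give each source $a$ an independent uniformly random ordering $\pi_a$ of $T\setminus\{b_0\}$. Add a path $a=v_{a,1},\dots,v_{a,\tau-1},b_0$ with new internal vertices, and an arc from each $v_{a,i}$ to $\pi_a(i)$.

Take $k$-sets $A\subseteq S$ and $Q\subseteq T\setminus\{b_0\}$. For $a\in A$, let $u_a=\pi_a(i_a)$ be the first element of $Q$ in $\pi_a$. With probability $k!/k^k$, the $u_a$ are distinct.

In that case put $X=\{v_{a,i_a}:a\in A\}$ and $B=Q\cup\{b_0\}$. Then $X$ is an $A$-$B$ separator and $X=\partial_A R_A(X)$. Each vertex of $X$ has an arc to its own $u_a$, and any one of them can also follow its path to $b_0$. By (∗) and Lemma 2.2, $X$ is important. Since $X$ determines $A$ and $Q$, taking expectations proves the lemma. ∎

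*Proof of Theorem 1.2.* The upper bounds are Theorem 1.1 and Lemma 3.1. The lower bound in part 3 is Lemma A.1.

For part 1 with $\sigma\ge k$, combine Lemma A.1 with $k!/k^k\ge e^{-k}$ and with $(x/k)^k\le\binom xk\le\binom x{\le k}\le(ex/k)^k$ for $x\ge k$. If $\sigma<k$, then $\binom\sigma{\le k}\le2^k$. Here we use the star from [ALLS25]: join one source to every terminal. Each nonempty $B\subseteq T$ is then an important separator between that source and $B$.

For part 2, take a balanced binary out-tree with the source as root and $T$ as its leaves. It has $2\tau-1$ vertices. Let $X$ be an antichain, and let $B$ be the set of leaves in its subtrees. An $X$-$B$ separator must meet each of these subtrees, and it can use just one vertex in a subtree only by taking the root of that subtree. So $X$ is important. Only $O(\tau\log\tau)$ pairs of vertices are comparable. Hence there are $(1-o(1))\binom{2\tau-1}k$ antichains of size $k$. ∎

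*Proof of the lower bound in Theorem 1.4.* Let $T=\{b_1,\dots,b_\tau\}$, and let $T^*$ consist of the last $k$ terminals. Give each source $a$ its own complete binary out-tree of depth $k-1$. From each leaf $\ell$, start a new path $\ell=v_{\ell,1},\dots,v_{\ell,\tau-k}$. Add an arc from each $v_{\ell,i}$ to $b_i$, and arcs from $v_{\ell,\tau-k}$ to all of $T^*$. There are $2^{k-1}\sigma(\tau-k)$ vertices $v_{\ell,i}$.

Fix one of them, $v=v_{\ell,i}$, belonging to the source $a$. Let $F$ consist of $v$ and the $k-1$ siblings of the vertices on the tree path from $a$ to $\ell$. Let $B=T^*\cup\{b_i\}$. Then $F$ is an $a$-$B$ separator of size $k$, and $F=\partial_{\{a\}}R_{\{a\}}(F)$.

By Lemma 2.4, there is an important $a$-$B$ separator $X$ of size at most $k$ that avoids $R_{\{a\}}(F)$. As in the proof of Lemma 2.2, $X$ is an $F$-$B$ separator. There are $k$ disjoint paths from $F$ to $T^*$, and in addition the arc from $v$ to $b_i$. By (∗), $v\in X$. ∎
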